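\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Poisson pair correlation in QKR]{Poisson pair correlation in the quantum kicked rotor model at all kick strengths}
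\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum kicked rotor; Level statistics; Pair correlation; Weyl sums; Jensen's formula}

\begin{abstract}
We study the quasi-energies of the quantum kicked rotor
$$U=e^{-iV(x)}e^{2\pi i(\alpha X^2+\beta X)},\qquad X=-i\partial_x,$$
restricted to $N$ consecutive momenta. For every real analytic kick $V$, including $V=\kappa\cos x$ with arbitrary $\kappa$, and for Lebesgue almost every $(\alpha,\beta)\in\T^2$, we prove that their pair correlation converges to that of a Poisson process as $N\to\infty$. This establishes the two-point form of a prediction of Feingold--Fishman--Grempel--Prange [{\it Phys. Rev. B} 31, 6852 (1985)]. The proof combines Weyl sum bounds for traces, Jensen's formula in the quasi-momentum, and orthogonality of the phases of closed paths.
\end{abstract}

\maketitle

\section{Introduction and Main result}

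The quantum kicked rotor of Casati, Chirikov, Ford and Izrailev \cite{CCFI79} is the quantization of the standard map. Its evolution over one period is the unitary operator
\begin{equation}\label{eq:U}
U=CD,\qquad C=e^{-iV(x)},\qquad D=e^{2\pi i(\alpha X^2+\beta X)},\qquad X=-i\partial_x,
\end{equation}
on $L^2(\R/2\pi\Z)\cong\ell^2(\Z)$. The standard kick is $V=\kappa\cos x$. A period $\tau$ and a quasi-momentum $p_0$ correspond to $\alpha=-\tau/4\pi$ and $\beta=-\tau p_0/2\pi$.

Quantum levels are generally expected to be Poisson distributed when the classical motion is integrable \cite{BT77}, and to repel each other when it is chaotic \cite{BGS84}. The kicked rotor is the best known exception. Fishman, Grempel and Prange \cite{FGP82} argued that the phases $\alpha n^2$ act like disorder in momentum space. Feingold, Fishman, Grempel and Prange \cite{FFGP85} then predicted, with numerical support, that {\bf the quasi-energies have Poisson statistics, even when the classical map is strongly chaotic}. See \cite{Izr90,BCGZ26} for reviews of the physics literature.

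Rigorous results on this prediction concern the case {\bf without kicks}, where the quasi-energies are $\alpha n^2+\beta n$ modulo one. Rudnick and Sarnak \cite{RS98} proved Poisson pair correlation for $\beta=0$ and almost every $\alpha$. Two-parameter families were studied by Zelditch \cite{Zel98} and Marklof--Yesha \cite{MY18}. For operators with hopping, Poisson statistics is known in random models, by work of Molchanov \cite{Mol81}, Minami \cite{Min96} and Stoiciu \cite{Sto06}. Those proofs need many independent random variables, whereas \eqref{eq:U} has two parameters. Moreover, pure point spectrum alone does not force Poisson statistics: Kr\"uger \cite{Kru12} found skew-shift CMV matrices with point spectrum and with the statistics of a circle rotation.

For nonconstant $V$, the mathematical literature has dealt mainly with the spectral type. Casati and Guarneri \cite{CG84} found continuous spectrum at certain Liouville periods, and Bourgain \cite{Bou02} proved localization for small kicks. Recently Shi and Wen \cite{SW26} proved localization at every coupling for $\lambda\Delta+\tan\pi(\theta+n^2\alpha)$. Their key idea is to pass to a unitary matrix of the form $CD$, to write the traces of its powers as quadratic Weyl sums, and to deduce determinant bounds from the equidistribution of its eigenvalues.

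Here we use this idea to study level statistics, and we prove {\bf Poisson pair correlation at every kick strength}. We know of no earlier theorem on the local level statistics of \eqref{eq:U} for a nonconstant kick, however small.

\subsection{Main result}
For a finite interval $I\subset\Z$, put $d_I(n)=\dist(n,\Z\setminus I)$. A unitary $\widetilde C$ on $\ell^2(I)$, independent of $\alpha$ and $\beta$, is a \emph{truncation} of $C$ with constants $A_1,c_1>0$ if
\begin{equation}\label{eq:trunc}
\|(\widetilde C-C)\delta_n\|\le A_1e^{-c_1d_I(n)},\qquad n\in I.
\end{equation}
A sequence of truncations $\widetilde C_N$ on $[1,N]$ is \emph{admissible} if its constants do not depend on $N$. One example is the circulant matrix $\sum_{j\in\Z}C(n+jN,m)$, with eigenvalues $e^{-iV(2\pi l/N)}$, which is the usual choice in numerical work. Another is the exponential of the compression of $-iV$ to $[1,N]$.

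Let $e^{2\pi i\xi_1},\dots,e^{2\pi i\xi_N}$ be the eigenvalues of $\widetilde U_N=\widetilde C_ND|_{[1,N]}$, with multiplicity. Their pair correlation is
\begin{equation}\label{eq:R}
R_N(g;\alpha,\beta)=\frac1N\sum_{i\ne j}\sum_{m\in\Z}g\big(N(\xi_i-\xi_j+m)\big).
\end{equation}

\begin{thm}\label{thm:main}
Let $V$ be real analytic and $2\pi$-periodic. There is a set $\cG_V\subset\T^2$ of full Lebesgue measure such that, for every $(\alpha,\beta)\in\cG_V$, every admissible sequence of truncations and every $g\in C_c(\R)$,
\begin{equation*}
\lim_{N\to\infty}R_N(g;\alpha,\beta)=\int_\R g(x)\,dx.
\end{equation*}
\end{thm}

In particular, the number of quasi-energies in a uniformly random arc of length $s/N$ has variance tending to $s$; take $g(x)=\max(s-|x|,0)$. For a prescribed quasi-momentum, such as $\beta=0$, the conclusion holds in most momentum windows.

\begin{cor}\label{cor:windows}
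Let $R_N^b$ denote the pair correlation on the window $b+[1,N]$, formed with the translate of $\widetilde C_N$. For almost every $\alpha$, every $\beta$, every $g\in C_c(\R)$ and every $\eta>0$, the upper density of
\begin{equation*}
\Big\{b\ge0:\ \Big|R_N^b(g;\alpha,\beta)-\int g\Big|\ge\eta\Big\}
\end{equation*}
tends to zero as $N\to\infty$.
\end{cor}

\begin{rem}
We do not prove convergence of the higher correlations or of the gap distribution. To our knowledge the latter is open for almost every $(\alpha,\beta)$ even when $V=0$. We also do not treat a prescribed $\beta$ on the fixed window $[1,N]$.
\end{rem}

\subsection{Idea of the proof and new ingredients}
The pair correlation is a weighted sum of $|\Tr\widetilde U_N^k|^2$ over $|k|\lesssim N$. The trace is a sum over closed paths. A path of $k$ steps that stays near $n$ contributes a character of $(\alpha,\beta)$ with frequency close to $k(n^2,n)$. The proof has three parts.

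First, only paths within a distance $(\log N)^{100}$ of their starting point matter. The results quoted above do not give this for large kicks, so we prove it. The lower bound for the determinant follows \cite{SW26}. For the cofactors we use an exponential weight and a regularized determinant, in the spirit of \cite{BJ02,Bro86}. This works once ballistic motion is excluded. We exclude it by applying Herman's subharmonicity argument \cite{Her83}, in the variable $e^{2\pi i\beta}$, to principal minors of $U^t$.

Second, two distant sites $n,n'$ produce frequencies in a narrow sector around the direction $(n+n',1)$. Disjoint sectors are orthogonal. Together with a positive majorant, this gives a variance bound with a power saving. No smoothness of eigenvalues or eigenfunctions is needed.

Third, nearby sites must not produce too many close pairs. In random models this is Minami's estimate. Our substitute comes from the discriminant of a block of length $\ell$. It is a polynomial in $e^{2\pi i\beta}$ whose lowest coefficient is a product of principal minors of the kick, and therefore has modulus at least $e^{-A\ell}$.

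\subsection{Structure of the paper}
Section~\ref{sec:notation} fixes the notation. Section~\ref{sec:minors} contains the two applications of Jensen's formula in $\beta$. Section~\ref{sec:green} bounds traces, determinants and cofactors, and shows that the evolution is local. Section~\ref{sec:pairs} estimates the contributions of distant and nearby sites. Theorem~\ref{thm:main} and Corollary~\ref{cor:windows} are proved in Section~\ref{sec:proof}. Two routine lemmas are proved in Appendix~\ref{app}.

\section{Notation}\label{sec:notation}
\begin{itemize}
\item $\T=\R/\Z$, $e(t)=e^{2\pi it}$, and $\|t\|_\T=\dist(t,\Z)$.
\item On $\ell^2(\Z)$ we have $X\delta_n=n\delta_n$ and $V(n,m)=\hat V(n-m)$. We fix $\rho>0$ with $\sum_n|\hat V(n)|e^{2\rho|n|}<\infty$.
\item $P_I$ is the projection onto $\ell^2(I)$. On $\ell^2(I)$ we set
\begin{equation*}
V_I=P_IVP_I,\qquad C_I=e^{-iV_I},\qquad D_I=P_IDP_I,\qquad U_I=C_ID_I.
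\end{equation*}
The subscript is dropped when $I=\Z$.
\item $V_I^\ep$ has entries $\hat V(n-m)e^{\ep(n-m)}$, and $T_I=e^{-iV_I^\ep}D_I$. For finite $I$ this equals $e^{\ep X}U_Ie^{-\ep X}$.
\item With $S\delta_n=\delta_{n+1}$, we have the covariance relation
\begin{equation}\label{eq:cov}
S^{-n}U_{I+n}(\beta)S^n=e(\alpha n^2+\beta n)\,U_I(\beta+2\alpha n).
\end{equation}
It also holds for $T_I$, and for translates of any truncation.
\item $s_j(M)$ are the singular values of a matrix $M$, $\adj M$ is its adjugate, and $\wedge^jM$ is its $j$-th exterior power.
\item $\cD$ is the set of $\alpha$ with $\inf_{q\ge1}q^2\|q\alpha\|_\T>0$. It has full measure.
\item For a measure $\nu$ on $\T$, $\hat\nu(k)=\int e(k\xi)\,d\nu(\xi)$. For $f$ on $\R$, $\hat f(y)=\int f(x)e(-xy)\,dx$.
\item $A$ and $c$ denote positive constants that may change from line to line. They may depend on $V$, on a fixed test function, on the constants in \eqref{eq:trunc}, and on $\alpha$ when a statement assumes $\alpha\in\cD$. They never depend on $\beta$ or on an interval.
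\end{itemize}

\section{Principal minors and averaging over the quasi-momentum}\label{sec:minors}

In this section $\alpha$ is arbitrary. We start with the locality of a single kick.

\begin{lem}\label{lem:local}
Let $I$ be a finite interval or $\Z$.
\begin{enumerate}
\item The operators $T_I^{\pm1}$ are holomorphic in $\ep$ and have norm at most $A$ for $|\ep|\le\rho$.
\item $|C_I(n,m)|\le Ae^{-\rho|n-m|}$, and $\|(C_I-C)\delta_n\|\le Ae^{-\rho d_I(n)}$ for finite $I$.
\item Let $I$ be finite and $\ep\in[-\rho,\rho]$. Let $W_I$ be a product of $k$ factors $T_I$ or $T_I^*$, and let $W$ be the same product on $\Z$. Then $|\Tr W_I-\sum_{n\in I}W(n,n)|$ is at most $A^k$, and at most $Ak$ if $\ep=0$.
\end{enumerate}
\end{lem}

See Appendix~\ref{app:local} for the proof.

\subsection{Minors of the kick}

\begin{lem}\label{lem:minors}
There are $c_0\in(0,1)$ and $n_0\ge1$ with the following properties.
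\begin{enumerate}
\item If $J$ is an initial segment of a finite interval $I$, and both $J$ and $I\setminus J$ have at least $n_0$ points, then $|\det P_JC_IP_J|\ge c_0$.
\item For $\ell\ge2n_0$ there is a truncation $C^\sharp_\ell$ on $[1,\ell]$, with constants independent of $\ell$, all of whose leading principal minors have modulus at least $c_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P=P_{(-\infty,0]}$. Write $V=V_++V_-$, where $V_+$ contains the nonnegative Fourier modes and $V_-$ the negative ones. The Wiener--Hopf factorization
\begin{equation*}
PCP=(Pe^{-iV_+}P)(Pe^{-iV_-}P)
\end{equation*}
shows that $PCP$ is invertible on the range of $P$, since the factors have inverses $Pe^{iV_\pm}P$. The operator $H=(1-P)CP$ is Hilbert--Schmidt, and $P-H^*H=(PCP)^*(PCP)$. Hence $\det(1-H^*H)>0$.

Translate $I$ so that $J=I\cap(-\infty,0]$, and put $H_I=P_{I\setminus J}C_IP_J$. Unitarity gives $|\det P_JC_IP_J|^2=\det(1-H_I^*H_I)$. By Lemma~\ref{lem:local}(2) and dominated convergence, $H_I\to H$ in Hilbert--Schmidt norm as both ends of $I$ tend to infinity. This proves (1).

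For (2), let $I=[1,\ell]$, and let $M_-$ and $M_+$ be the upper left and lower right $n_0\times n_0$ blocks of $C_I$. Complementary principal minors of a unitary matrix have equal moduli, so $|\det M_\pm|\ge c_0$. Choose unitaries $O_\pm$ that make $O_\pm M_\pm$ triangular. These matrices are contractions, so all their principal minors have modulus at least $c_0$. Set $C^\sharp_\ell=(O_-\oplus1\oplus O_+)C_I$. It is a truncation by Lemma~\ref{lem:local}(2).

Its leading minors of order at most $n_0$ are principal minors of $O_-M_-$. Those of order between $n_0$ and $\ell-n_0$ have the same moduli as for $C_I$. The remaining ones are complementary to principal minors of $O_+M_+$.
\end{proof}

These minors are the lowest coefficients of certain polynomials in $z=e(\beta)$.

\begin{lem}\label{lem:lowest}
Let $\widetilde C$ be a matrix on a finite interval $I$, and let $J$ be the initial segment with $j$ points. Put $\sigma_J=\sum_{n\in J}n$ and $m_J=\det P_J\widetilde CP_J$. Then, for $t\ge1$,
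\begin{equation*}
z^{-\sigma_J}\Tr\wedge^j(\widetilde CD_I)\qquad\text{and}\qquad z^{-t\sigma_J}\det P_J(\widetilde CD_I)^tP_J
\end{equation*}
are polynomials in $z$. Their constant terms have moduli $|m_J|$ and $|m_J|^t$.
\end{lem}

\begin{proof}
The matrix $\wedge^jD_I$ is diagonal in the basis indexed by the $j$-element subsets $J'\subset I$. Its entries are unimodular constants times $z^{\sigma_{J'}}$, and $\sigma_{J'}>\sigma_J$ unless $J'=J$. Thus $z^{-\sigma_J}\wedge^j(\widetilde CD_I)$ is a polynomial. At $z=0$ it equals a unimodular constant times $(\wedge^j\widetilde C)\Pi_J$, where $\Pi_J$ projects onto the basis vector $J$. Take the trace, and the $(J,J)$ entry of the $t$-th power.
\end{proof}

\subsection{Close pairs in a block}

\begin{prop}\label{prop:close}
Let $\ell\ge2n_0$, and let $\lambda_1,\dots,\lambda_\ell$ be the eigenvalues of $C^\sharp_\ell D_{[1,\ell]}$. For $0<\delta<1/\ell$,
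\begin{equation}\label{eq:close}
\int_\T\#\{(i,j):i\ne j,\ |\lambda_i-\lambda_j|<\delta\}\,d\beta\le\frac{A\,\ell\log\ell}{\log(1/(\ell\delta))}.
\end{equation}
\end{prop}

\begin{proof}
Regard $z$ as a complex variable. By Lemma~\ref{lem:lowest}, the characteristic polynomial is $\sum_{i=0}^\ell(-1)^ia_i(z)\lambda^{\ell-i}$, where
\begin{equation*}
a_i(z)=z^{i(i+1)/2}(b_i+O(z)),\qquad b_0=1,\qquad |b_i|\ge c_0.
\end{equation*}
Substitute $\lambda=z^jy$ with $1\le j\le\ell$. The terms of lowest order in $z$ are exactly those with $i=j-1$ and $i=j$. By Hurwitz's theorem there is an eigenvalue $z^j(b_j/b_{j-1}+o(1))$ as $z\to0$. These $\ell$ eigenvalues are distinct for small $z\neq0$, so they are all the eigenvalues.

The discriminant $\Disc(z)=\prod_{i<j}(\lambda_i-\lambda_j)^2$ is a polynomial in $z$. Its lowest nonzero coefficient therefore has modulus
\begin{equation*}
\prod_{i=1}^{\ell}|b_i/b_{i-1}|^{2(\ell-i)}=\prod_{i=1}^{\ell-1}|b_i|^2\ge c_0^{2\ell}.
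\end{equation*}
Jensen's formula gives
\begin{equation}\label{eq:disc}
\int_\T\log|\Disc(e(\beta))|\,d\beta\ge-A\ell.
\end{equation}

Now let $|z|=1$ and $r=1-1/\ell$. For $|\zeta|=1$ we have
\begin{equation}\label{eq:radial}
|1-r\zeta|^2=(1-r)^2+r|1-\zeta|^2.
\end{equation}
Consequently
\begin{equation*}
\Psi(\zeta):=\log|1-r\zeta|+\tfrac12\log\tfrac1r-\log|1-\zeta|\ \ge\ \log^+\frac1{\ell|1-\zeta|}.
\end{equation*}
On the other hand,
\begin{equation*}
\sum_{i,j}\log|1-r\lambda_i\bar\lambda_j|=-\sum_{k\ge1}\frac{r^k}k\Big|\sum_i\lambda_i^k\Big|^2\le0,
\end{equation*}
and the terms with $i=j$ add up to $-\ell\log\ell$. Since $\log(1/r)\le2/\ell$, we get
\begin{equation*}
\sum_{i\ne j}\Psi(\lambda_i\bar\lambda_j)\le\ell\log\ell+\ell-\log|\Disc|.
\end{equation*}
Each pair counted in \eqref{eq:close} contributes at least $\log(1/(\ell\delta))$ to the left side. Integrate and use \eqref{eq:disc}.
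\end{proof}

\subsection{Absence of ballistic motion}
Call a bounded measurable family of operators $B(\beta)$ \emph{covariant} if $S^{-1}B(\beta)S=B(\beta+2\alpha)$. Put $\|B\|_2^2=\int_\T\|B(\beta)\delta_0\|^2d\beta$. The displacement after $t$ kicks is the covariant self-adjoint family
\begin{equation}\label{eq:Z}
Z_t=U^{-t}XU^t-X=\sum_{s=0}^{t-1}U^{-s}Z_1U^s,\qquad Z_1=-D^{-1}V'D,
\end{equation}
where $V'=dV/dx$. In particular $\|Z_t\|\le t\|V'\|_\infty$. We use the asymptotic velocity $\lim Z_t/t$, as in \cite{AK98}.

\begin{prop}\label{prop:velocity}
We have $\|Z_t\|_2=o(t)$ as $t\to\infty$.
\end{prop}

\begin{proof}
\emph{Step 1: the limit exists.} If $B$ is covariant up to a unimodular scalar, then
\begin{equation*}
\int|B(n,0)|^2d\beta=\int|B(0,-n)|^2d\beta,
\end{equation*}
so $\|B\|_2=\|B^*\|_2$. For covariant $B$ this gives
\begin{equation*}
\|U^{-1}BU\|_2=\|BU\|_2=\|U^*B^*\|_2=\|B^*\|_2=\|B\|_2.
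\end{equation*}
Thus $B\mapsto U^{-1}BU$ is an isometry fixing the identity. By von Neumann's ergodic theorem, $Z_t/t$ is Cauchy in $\|\cdot\|_2$. By covariance and the uniform norm bound, it converges strongly on $L^2(\T;\ell^2(\Z))$ to a bounded self-adjoint covariant family $Z_\infty$. The isometry preserves inner products with the identity, so
\begin{equation}\label{eq:meanzero}
\int Z_\infty(0,0)\,d\beta=\int Z_1(0,0)\,d\beta=0.
\end{equation}

Fix $v>0$. Let $\Pi=\mathbf 1_{(v,\infty)}(Z_\infty)$, which is covariant, and let $p=\|\Pi\|_2^2$. The operators $t^{-1}U^{-t}XU^t=X/t+Z_t/t$ converge to $Z_\infty$ on the domain of $X$. Hence their bounded continuous functions converge strongly \cite[Theorems VIII.20 and VIII.25]{RS80}. Take a function equal to $1$ on $(-\infty,v/2]$ and to $0$ on $[v,\infty)$. We obtain
\begin{equation}\label{eq:escape}
\int\|P_{(-\infty,vt/2]}U^t\Pi\delta_0\|^2d\beta\longrightarrow0.
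\end{equation}

\emph{Step 2: an inequality from Jensen's formula.} Let $I=[-R,R]$ and $J=[-R,0]$ with $R\ge n_0$. On $\ell^2(J)$ put $M=(P_JU_I^tP_J)^*(P_JU_I^tP_J)$, so that $0\le M\le1$. Lemmas~\ref{lem:minors}(1) and \ref{lem:lowest} and Jensen's formula give
\begin{equation*}
\int\Tr(-\log M)\,d\beta\le2t\log(1/c_0).
\end{equation*}
Let $P=P_{(-\infty,0]}$ and $\phi_n=P\Pi\delta_n$. The sum of the rank one operators $\langle\phi_n,\cdot\rangle\phi_n$ is at most $1$. For $0<\delta<1$ we have both $-\log M\ge0$ and $-\log M\ge\log(1/\delta)(1-M/\delta)$. Therefore
\begin{equation*}
\Tr(-\log M)\ge\log(1/\delta)\sum_{-vt/2\le n\le0}\Big(\|P_J\phi_n\|^2-\delta^{-1}\|P_JU_I^tP_J\phi_n\|^2\Big).
\end{equation*}
Integrate and let $R\to\infty$. Since $U_IP_I\to U$ strongly, this yields
\begin{equation}\label{eq:flux}
\log(1/\delta)\sum_{-vt/2\le n\le0}\int\Big(\|\phi_n\|^2-\delta^{-1}\|PU^t\phi_n\|^2\Big)d\beta\le2t\log(1/c_0).
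\end{equation}

\emph{Step 3: the limit vanishes.} By covariance, as $n\to-\infty$,
\begin{equation*}
\int\|\phi_n-\Pi\delta_n\|^2d\beta=\int\|P_{(|n|,\infty)}\Pi\delta_0\|^2d\beta\to0,\qquad\int\|\phi_n\|^2d\beta\to p.
\end{equation*}
For $-vt/2\le n\le0$, covariance also bounds $\int\|PU^t\Pi\delta_n\|^2d\beta$ by the integral in \eqref{eq:escape}. Divide \eqref{eq:flux} by $t$ and let $t\to\infty$. We find
\begin{equation*}
\tfrac12vp\log(1/\delta)\le2\log(1/c_0).
\end{equation*}
As $\delta$ is arbitrary, $p=0$, and so $\Pi=0$ by covariance. As $v$ is arbitrary, $Z_\infty\le0$. Now \eqref{eq:meanzero} gives $\|Z_\infty\|_2=0$.
\end{proof}

\section{Green function decay and locality of the evolution}\label{sec:green}

Throughout this section $\alpha\in\cD$, and $I$ is an interval with $\ell$ points. We estimate the numerator and the denominator in
\begin{equation}\label{eq:cramer}
(1-wU_I)^{-1}=\frac{\adj(1-wU_I)}{Q_I(w)},\qquad Q_I(w)=\det(1-wU_I).
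\end{equation}

\subsection{Traces and the lower bound for $Q_I$}
The three lemmas of this subsection adapt \cite[Section 4]{SW26}.

\begin{lem}\label{lem:weyl}
For $1\le|k|\le\ell^{1/16}$ and all $b\in\R$, we have $|\sum_{n\in I}e(k\alpha n^2+bn)|\le A\ell^{7/8}$.
\end{lem}

The proof is recalled in Appendix~\ref{app:weyl}. For a product $W_I$ as in Lemma~\ref{lem:local}(3), define its \emph{degree} as the number of factors $T_I$ minus the number of factors $T_I^*$.

\begin{lem}\label{lem:traces}
\begin{enumerate}
\item For $1\le k\le\ell^{1/16}$, we have $|\Tr U_I^k|\le Ak^2\ell^{7/8}$.
\item Fix $\ep$ and a product $W$. As $\ell\to\infty$, $\ell^{-1}\Tr W_I$ tends to $\int W(0,0)\,d\beta$ if the degree is zero, and to $0$ otherwise. The convergence is uniform in $\beta$ and in the position of $I$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ have degree $h$, and let $\varphi(\beta)=W(0,0)$, which is continuous. By \eqref{eq:cov},
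\begin{equation*}
\sum_{n\in I}W(n,n)=\sum_{n\in I}e\big(h(\alpha n^2+\beta n)\big)\,\varphi(\beta+2\alpha n).
\end{equation*}
Lemma~\ref{lem:local}(3) compares this sum with $\Tr W_I$. To prove (2), approximate $\varphi$ uniformly by trigonometric polynomials. Then use Lemma~\ref{lem:weyl} if $h\ne0$, and the irrationality of $\alpha$ if $h=0$.

For $W=U^k$ we have $\varphi'=2\pi i\sum_{j<k}\langle\delta_0,U^{k-j}XU^j\delta_0\rangle$. Since $\|XU^j\delta_0\|=\|Z_j\delta_0\|\le Aj$, it follows that $|\varphi'|\le Ak^2$. By Cauchy--Schwarz and Parseval, the Fourier coefficients of $\varphi$ have $\ell^1$ norm at most $Ak^2$. Apply Lemma~\ref{lem:weyl} to each Fourier mode to get (1).
\end{proof}

\begin{lem}\label{lem:Q}
There is a set $\Theta=\Theta(I,\alpha,\beta)\subset\T$ of measure at most $\ell e^{-\ell^{1/64}}$ such that
\begin{equation*}
|Q_I(re(\theta))|\ge r^{\ell/2}\exp(-A\ell^{63/64}),\qquad\theta\notin\Theta,\quad0<r\le1.
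\end{equation*}
\end{lem}

\begin{proof}
Let $e(\xi_j)$ be the eigenvalues of $U_I$. The Erd\H os--Tur\'an inequality \cite[Chapter 2]{KN74} bounds the discrepancy of the $\xi_j$ by
\begin{equation*}
\frac AK+A\sum_{k=1}^K\frac{|\Tr U_I^k|}{k\ell}.
\end{equation*}
With $K=\lfloor\ell^{1/32}\rfloor$, Lemma~\ref{lem:traces}(1) makes this at most $A\ell^{-1/32}$.

Put $\eta=e^{-\ell^{1/64}}$, and let $\Theta$ consist of those $\theta$ with $|1-e(\theta+\xi_j)|<\eta$ for some $j$. Its measure is at most $\ell\eta$. The function $u(x)=\max(\log|1-e(x)|,\log\eta)$ has nonnegative mean and variation $2\log(2/\eta)$. By Koksma's inequality \cite[Chapter 2]{KN74}, the average of $u$ over a finite set differs from its mean by at most the discrepancy times the variation. Hence, for $\theta\notin\Theta$,
\begin{equation*}
\log|Q_I(e(\theta))|=\sum_ju(\theta+\xi_j)\ge-A\ell^{31/32}\log(2/\eta)\ge-A\ell^{63/64}.
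\end{equation*}
The case $r<1$ follows from \eqref{eq:radial}.
\end{proof}

\subsection{The upper bound for the cofactors}

\begin{prop}\label{prop:cofactor}
For all large $\ell$, all $\beta$, all $|w|\le1$ and all $x,y\in I$ with $|x-y|\ge\ell/5$,
\begin{equation*}
|\adj(1-wU_I)(x,y)|\le e^{-c\ell}.
\end{equation*}
\end{prop}

\begin{proof}
By the maximum principle we may assume $|w|=1$.

\emph{Step 1: singular values of $T_I^t$.} By Proposition~\ref{prop:velocity}, fix $t$ with $\|Z_t\|_2\le t/100$. For small real $\ep$, Lemma~\ref{lem:local}(1) gives
\begin{equation*}
T^t=U^t(1+\ep Z_t)+O_t(\ep^2),\qquad T^{*t}T^t-1=2\ep Z_t+O_t(\ep^2).
\end{equation*}
Fix $|\ep|>0$ so small that, for both signs of $\ep$, we have $\|T^{*t}T^t-1\|_2<|\ep|t/40$ and $\|T_I^{*t}T_I^t-1\|\le1/2$ for all $I$. Then $|\log s_j(T_I^t)|\le|s_j(T_I^t)^2-1|$. By Cauchy--Schwarz and Lemma~\ref{lem:traces}(2), for large $\ell$,
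\begin{equation}\label{eq:sing}
\sum_j|\log s_j(T_I^t)|\le\Big(\ell\,\Tr(T_I^{*t}T_I^t-1)^2\Big)^{1/2}\le\frac{|\ep|t\ell}{40}.
\end{equation}

\emph{Step 2: the mean of a regularized determinant.} For $0<\delta<1$ put
\begin{equation*}
h(w)=\tfrac12\log\det\big((1-wT_I)^*(1-wT_I)+\delta^2\big).
\end{equation*}
Since $|w|=1$,
\begin{equation*}
e^{2h(w)}=\left|\det\begin{pmatrix}1-wT_I&\delta\\-\delta&1-\bar wT_I^*\end{pmatrix}\right|=|\det(B_0+wB_1)|,
\end{equation*}
where
\begin{equation*}
B_0=\begin{pmatrix}1&\delta\\0&-T_I^*\end{pmatrix},\qquad B_1=\begin{pmatrix}-T_I&0\\-\delta&1\end{pmatrix}.
\end{equation*}
We have $|\det B_0|=1$, because $T_I$ is similar to a unitary. Also
\begin{equation*}
B:=B_0^{-1}B_1=-\diag\big(T_I,(T_I^*)^{-1}\big)+O(\delta).
\end{equation*}
Let $\mu_i$ be the eigenvalues of $B$. Jensen's formula and Weyl's inequality between products of eigenvalues and of singular values \cite[Section II.3]{Bha97} give
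\begin{align*}
2\int_\T h(e(\theta))\,d\theta=\frac1t\sum_i\log^+|\mu_i^t|&\le\frac1t\sum_i\log^+s_i(B^t)\\
&\le\frac1t\sum_j|\log s_j(T_I^t)|+O_t(\delta\ell).
\end{align*}
By \eqref{eq:sing}, we can fix $\delta$ so that the mean of $h$ is at most $|\ep|\ell/50$.

\emph{Step 3: a uniform bound.} Approximate $s\mapsto\log(s+\delta^2)$ uniformly by a polynomial, on a bounded interval containing the spectra of all the matrices $(1-wT_I)^*(1-wT_I)$. The resulting approximation of $h(w)$ is a Laurent polynomial in $w$. Its coefficient of $w^j$ is a fixed combination of traces of products of degree $j$. By Lemma~\ref{lem:traces}(2), these are $o(\ell)$ for $j\ne0$. Thus $h$ differs from its mean by $o(\ell)$, uniformly in $w$ and $\beta$. So $h(w)\le|\ep|\ell/40$ for large $\ell$.

The norm of $\adj(1-wT_I)$ is the product of the $\ell-1$ largest singular values of $1-wT_I$. It is therefore at most $\delta^{-1}e^{h(w)}$. Give $\ep$ the sign of $x-y$. Then
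\begin{equation*}
|\adj(1-wU_I)(x,y)|=e^{-\ep(x-y)}|\adj(1-wT_I)(x,y)|\le\delta^{-1}e^{-|\ep|\ell/5+|\ep|\ell/40},
\end{equation*}
which proves the claim.
\end{proof}

\subsection{Locality of the evolution}
We pass from resolvents to powers by integrating over a circle close to the spectrum, as in \cite{DT07}.

\begin{prop}\label{prop:evolution}
Let $I=[n-L,n+L]$. Let $\widetilde U$ be either $U$, or $\widetilde CD_J$ for a truncation $\widetilde C$ on an interval $J\supset I$. Then, for all $\beta$ and all $k,L\ge1$,
\begin{equation*}
\|\widetilde U^k\delta_n-U_I^k\delta_n\|\le Ak^2e^{-L^{1/65}}.
\end{equation*}
\end{prop}

\begin{proof}
We may assume that $L$ is large. Put $r=e^{-1/(k+L)}$. For $0\le j\le k$,
\begin{equation*}
U_I^j(x,n)=r^{-j}\int_\T(1-re(\theta)U_I)^{-1}(x,n)\,e(-j\theta)\,d\theta.
\end{equation*}
Let $|x-n|\ge L/2$, so that $|x-n|\ge\#I/5$. For $\theta\notin\Theta$, the integrand is at most $e^{-cL}$ by \eqref{eq:cramer}, Lemma~\ref{lem:Q} and Proposition~\ref{prop:cofactor}. On $\Theta$ it is at most $(1-r)^{-1}\le2(k+L)$. Hence
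\begin{equation}\label{eq:tail}
|U_I^j(x,n)|\le A(k+L)Le^{-L^{1/64}},\qquad|x-n|\ge L/2.
\end{equation}
Write $\widetilde C=C$ in the case $\widetilde U=U$. Then
\begin{equation*}
\widetilde U^k\delta_n-U_I^k\delta_n=\sum_{j=0}^{k-1}\widetilde U^{k-1-j}(\widetilde C-C_I)D_IU_I^j\delta_n.
\end{equation*}
For $|x-n|<L/2$, we have $\|(\widetilde C-C_I)\delta_x\|\le Ae^{-cL}$ by \eqref{eq:trunc} and Lemma~\ref{lem:local}(2). For the other coordinates use \eqref{eq:tail} and $\|\widetilde C-C_I\|\le2$. The powers of $L$ are absorbed by lowering the exponent to $1/65$.
\end{proof}

\section{Contributions of distant and nearby sites}\label{sec:pairs}

Let $\cF$ be the set of even, nonnegative Schwartz functions with compactly supported Fourier transform. Fix $f\in\cF$. For large $N$ put
\begin{equation*}
L=\lceil(\log N)^{100}\rceil,\qquad K=\lceil N^{1/5}\rceil,
\end{equation*}
and
\begin{equation*}
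F_N(\xi)=\sum_{m\in\Z}f(N(\xi+m)),\qquad\Phi(\xi)=\Big|\frac1K\sum_{j=0}^{K-1}e(j\xi)\Big|^2.
\end{equation*}
The function $\Phi$ has mean $1/K$ and degree less than $K$. It is at least $4/\pi^2$ for $\|\xi\|_\T\le1/(2K)$. Since $f$ decays rapidly,
\begin{equation}\label{eq:majorant}
0\le F_N\le A(\Phi+N^{-10}).
\end{equation}
For finite positive measures $\nu,\nu'$ on $\T$ define
\begin{equation}\label{eq:Y}
Y(\nu,\nu')=\iint F_N(\xi-\xi')\,d\nu(\xi)\,d\nu'(\xi')=\frac1N\sum_k\hat f(k/N)\,\hat\nu(k)\overline{\hat\nu'(k)}.
\end{equation}
Define $Y^\Phi$ in the same way, with $\Phi$ in place of $F_N$.

Let $\nu_n$ and $\nu_n^L$ be the spectral measures at $\delta_n$ of $U$ and of $U_{[n-L,n+L]}$. Let $\tilde\nu_n$ be the spectral measure at $\delta_n$ of any $\widetilde U$ as in Proposition~\ref{prop:evolution}; this includes $\nu_n$. For $\alpha\in\cD$ and large $N$, that proposition gives
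\begin{equation}\label{eq:replace}
|\widehat{\tilde\nu_n}(k)-\widehat{\nu_n^L}(k)|\le N^{-10},\qquad k/N\in\supp\hat f.
\end{equation}
These measures can therefore be exchanged in \eqref{eq:Y} at a cost $O(N^{-10})$. In the rest of this section, sums over sites run over $[1,N]$ unless another range is shown.

\subsection{Distant sites}
The measures $\nu_n^L$ are defined for all $(\alpha,\beta)$. The next estimate needs no arithmetic condition.

\begin{prop}\label{prop:far}
Let $\E$ denote integration over $(\alpha,\beta)\in\T^2$. Then
\begin{equation*}
\E\,\Big|\frac1N\sum_{|n-n'|>2L}Y(\nu_n^L,\nu_{n'}^L)-\int f\Big|\le AN^{-1/20}.
\end{equation*}
\end{prop}

\begin{proof}
Write $Y_{n,n'}=Y(\nu_n^L,\nu_{n'}^L)$, and similarly $Y^\Phi_{n,n'}$. Both are nonnegative and symmetric in $n,n'$.

\emph{Step 1: frequencies and means.} For $k\ge1$, expand $\widehat{\nu_n^L}(k)$ over closed paths $m_1,\dots,m_k$ in $[n-L,n+L]$. Each path contributes a constant times $e(\alpha\sum m_i^2+\beta\sum m_i)$. Negative $k$ give the complex conjugates. Hence the $k$-th term of $Y_{n,n'}$ or $Y^\Phi_{n,n'}$ is a combination of characters $e(p\alpha+q\beta)$ with
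\begin{equation}\label{eq:freq}
|q-k(n-n')|\le2|k|L,\qquad|p-k(n^2-n'^2)|\le6|k|NL.
\end{equation}
If $|n-n'|>2L$ and $k\ne0$, then $q\ne0$. For such pairs,
\begin{equation}\label{eq:means}
\E Y_{n,n'}=\frac1N\int f,\qquad\E Y^\Phi_{n,n'}=\frac1K.
\end{equation}
So the pairs with $2L<|n-n'|\le N^{19/20}$ contribute at most $AN^{-1/20}$ in $L^1$. Put
\begin{equation*}
\Sigma=\frac2N\sum_{n'-n>N^{19/20}}Y_{n,n'}.
\end{equation*}
Its mean is $\int f+O(N^{-1/20})$. It remains to show that its variance is at most $AN^{-1/10}$.

\emph{Step 2: disjoint sectors.} Consider two pairs $(n,n')$ and $(m,m')$ from this sum, and let $d=n'-n$, $d'=m'-m$. For $k\ne0$, \eqref{eq:freq} gives
\begin{equation*}
|q|\ge\tfrac12|k|N^{19/20},\qquad|p-(n+n')q|\le10|k|NL.
\end{equation*}
Every frequency of $Y_{n,n'}-\E Y_{n,n'}$ thus satisfies $|p/q-(n+n')|\le20N^{1/20}L$. Hence $Y_{n,n'}$ and $Y_{m,m'}$ are uncorrelated unless
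\begin{equation}\label{eq:sector}
|(n+n')-(m+m')|\le40N^{1/20}L.
\end{equation}

\emph{Step 3: overlapping sectors.} The covariance is at most $\E(Y_{n,n'}Y_{m,m'})$. Call $d'$ \emph{exceptional} for $d$ if there are integers $k\ge1$ and $1\le k'<K$ with
\begin{equation*}
|kd-k'd'|\le2(k+k')L.
\end{equation*}
If $d'$ is not exceptional, then by \eqref{eq:freq} the functions $Y_{n,n'}$ and $Y^\Phi_{m,m'}$ have no nonzero frequency in common. By \eqref{eq:majorant} and \eqref{eq:means},
\begin{equation*}
\E(Y_{n,n'}Y_{m,m'})\le A\,\E Y_{n,n'}\,\big(\E Y^\Phi_{m,m'}+N^{-10}\big)\le\frac A{NK}.
\end{equation*}
If $d'$ is exceptional, we use $Y_{m,m'}\le A$ and get the bound $A/N$.

In the exceptional case $k(d-2L)\le k'(d'+2L)$, so $k\le4KN^{1/20}$. It follows that $|d'-kd/k'|\le10KN^{1/20}L$. Summing over $k$ and $k'$, we see that each $d$ has at most $AK^3N^{1/10}L$ exceptional values $d'$.

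There are at most $N^2$ pairs $(n,n')$. For each of them, \eqref{eq:sector} allows at most $AN^{1/20}L$ values of $m+m'$. The pair $(m,m')$ is determined by $m+m'$ and $d'$. The variance of $\Sigma$ is therefore at most
\begin{equation*}
AN^{1/20}L\Big(N\cdot\frac1{NK}+\frac{K^3N^{1/10}L}N\Big)\le A\big(N^{-3/20}L+N^{-1/4}L^2\big)\le AN^{-1/10}.\qedhere
\end{equation*}
\end{proof}

\subsection{Nearby sites}

\begin{prop}\label{prop:near}
For every $\alpha\in\cD$ and every $\beta$,
\begin{equation*}
\limsup_{N\to\infty}\frac1N\sum_{|n-n'|\le2L}Y(\nu_n,\nu_{n'})\le f(0).
\end{equation*}
\end{prop}

\begin{proof}
Put $\ell=L^2$. On the block $J_b=b+[1,\ell]$, form the Floquet matrix with the translate of $C_\ell^\sharp$. Let $\xi_i^b$ be its eigenphases, and $\nu_n^b$ its spectral measure at $\delta_n$. Then $\sum_{n\in J_b}\nu_n^b=\sum_i\delta_{\xi_i^b}$.

If $|n-n'|\le2L$, at least $\ell-4L$ blocks contain both $[n-L,n+L]$ and $[n'-L,n'+L]$. All of them have $-\ell\le b\le N$. By \eqref{eq:replace} and the positivity of $Y$,
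\begin{equation}\label{eq:blocks}
(\ell-4L)\sum_{|n-n'|\le2L}Y(\nu_n,\nu_{n'})\le\sum_{b=-\ell}^N\sum_{i,j}F_N(\xi_i^b-\xi_j^b)+o(1).
\end{equation}
Let $G(\beta)=\sum_{i\ne j}\Phi(\xi_i^0-\xi_j^0)$. By \eqref{eq:cov} and \eqref{eq:majorant},
\begin{equation}\label{eq:oneblock}
\sum_{i,j}F_N(\xi_i^b-\xi_j^b)\le\ell F_N(0)+AG(\beta+2\alpha b)+A\ell^2N^{-10}.
\end{equation}

We have $\Phi\le1$ everywhere, and $\Phi(\xi)\le1/K$ for $\|\xi\|_\T\ge K^{-1/2}$. Proposition~\ref{prop:close} with $\delta=2\pi K^{-1/2}$ gives
\begin{equation*}
\int_\T G\,d\beta\le\frac{\ell^2}K+\frac{A\ell\log\ell}{\log N}=o(\ell).
\end{equation*}
Moreover, $G$ is a combination of the functions $|\Tr(C_\ell^\sharp D_{J_0})^k|^2-\ell$ with $|k|<K$. So it is a trigonometric polynomial in $\beta$ of degree at most $K\ell$, and $0\le G\le\ell^2$. Since $\alpha\in\cD$, we have $|\sum_{b=-\ell}^Ne(2q\alpha b)|\le Aq^2$ for $q\ne0$. Therefore
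\begin{equation*}
\sum_{b=-\ell}^NG(\beta+2\alpha b)=(N+\ell+1)\int_\T G+O\big(\ell^2(K\ell)^3\big)=o(N\ell).
\end{equation*}
Insert this and \eqref{eq:oneblock} into \eqref{eq:blocks}, and divide by $N(\ell-4L)$. The claim follows because $F_N(0)\to f(0)$.
\end{proof}

\section{From local spectral measures to pair correlation}\label{sec:proof}

\subsection{A uniform bound for pair measures}
For a finite positive measure $\nu$ on $\T$, define a symmetric positive measure on $\R$ by
\begin{equation*}
\mu_N[\nu](g)=\frac1N\iint\sum_{m\in\Z}g\big(N(\xi-\xi'+m)\big)\,d\nu(\xi)\,d\nu(\xi').
\end{equation*}
For continuous $g$ put $\|g\|_*=\sum_{m\in\Z}\sup_{[m,m+1]}|g|$.

\begin{lem}\label{lem:bounded}
We have $|\mu_N[\nu](g)|\le2\|g\|_*\,\mu_N[\nu]([-1,1])$.
\end{lem}

\begin{proof}
Let $a_i=\nu([i/N,(i+1)/N))$ for $i\in\Z/N\Z$. For every integer $m$,
\begin{equation*}
\mu_N[\nu]([m,m+1])\le\frac1N\sum_ia_i(a_{i+m}+a_{i+m+1})\le\frac2N\sum_ia_i^2\le2\mu_N[\nu]([-1,1]).\qedhere
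\end{equation*}
\end{proof}

Every even nonnegative $g\in C_c(\R)$ is a $\|\cdot\|_*$-limit of functions in $\cF$. Indeed, convolve $g$ with an approximate identity taken from $\cF$. Fix a countable $\|\cdot\|_*$-dense subset $\cF_0\subset\cF$ containing a function $f_0\ge\mathbf 1_{[-1,1]}$.

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $N_j=j^{40}$. The bound of Proposition~\ref{prop:far} is summable along $N_j$. So for almost every $(\alpha,\beta)$,
\begin{equation}\label{eq:good}
\frac1N\sum_{|n-n'|>2L}Y(\nu_n^L,\nu_{n'}^L)\longrightarrow\int f\quad\text{along }N=N_j,\text{ for all }f\in\cF_0.
\end{equation}
Let $\cG_V$ be the set of $(\alpha,\beta)$ satisfying \eqref{eq:good} with $\alpha\in\cD$. It has full measure, and it does not depend on the truncations. Fix $(\alpha,\beta)\in\cG_V$.

\emph{Step 1: the operator on $\Z$.} Put $\mu_N=\mu_N[\nu_1+\dots+\nu_N]$. For $f\in\cF$ we have $\mu_N(f)=N^{-1}\sum_{n,n'}Y(\nu_n,\nu_{n'})$. By \eqref{eq:replace}, \eqref{eq:good}, Proposition~\ref{prop:near} and $Y\ge0$,
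\begin{equation}\label{eq:sandwich}
\int f\le\liminf\mu_N(f)\le\limsup\mu_N(f)\le\int f+f(0)
\end{equation}
along $N=N_j$, for $f\in\cF_0$. Taking $f=f_0$ shows that $\mu_{N_j}([-1,1])$ is bounded. By Lemma~\ref{lem:bounded}, \eqref{eq:sandwich} extends to all $f\in\cF$.

For $N_j\le N\le N_{j+1}$, positivity gives
\begin{equation*}
\frac{N_j}N\,\mu_{N_j}\Big(f\Big(\frac N{N_j}\,\cdot\Big)\Big)\le\mu_N(f)\le\frac{N_{j+1}}N\,\mu_{N_{j+1}}\Big(f\Big(\frac N{N_{j+1}}\,\cdot\Big)\Big).
\end{equation*}
Here $N_{j+1}/N_j\to1$, and $\|f(s\,\cdot)-f\|_*\to0$ as $s\to1$. By Lemma~\ref{lem:bounded} again, \eqref{eq:sandwich} holds along all $N$. In particular $\mu_N([-1,1])$ is bounded.

\emph{Step 2: the truncated operator.} Put $\tilde\mu_N=\mu_N[\sum_i\delta_{\xi_i}]$ and $S_N(k)=\sum_{n=1}^N\hat\nu_n(k)$. For $f\in\cF$,
\begin{equation*}
\mu_N(f)=\frac1{N^2}\sum_k\hat f(k/N)|S_N(k)|^2,\qquad\tilde\mu_N(f)=\frac1{N^2}\sum_k\hat f(k/N)|\Tr\widetilde U_N^k|^2.
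\end{equation*}
Apply \eqref{eq:replace} at the sites $L<n\le N-L$, and the trivial bound at the others. This gives $|\Tr\widetilde U_N^k-S_N(k)|\le AL$ for $k/N\in\supp\hat f$.

Choose a Gaussian $\gamma$ with $\hat\gamma\ge1$ on $\supp\hat f$. By Lemma~\ref{lem:bounded},
\begin{equation*}
\frac1{N^2}\sum_{k/N\in\supp\hat f}|S_N(k)|^2\le\mu_N(\gamma)\le A.
\end{equation*}
Cauchy--Schwarz now yields $|\tilde\mu_N(f)-\mu_N(f)|\le ALN^{-1/2}$. Thus \eqref{eq:sandwich} holds for $\tilde\mu_N$ and all $f\in\cF$. In particular $\tilde\mu_N([-1,1])$ is bounded. By Lemma~\ref{lem:bounded}, \eqref{eq:sandwich} then holds for $\tilde\mu_N$ and every even nonnegative $g\in C_c(\R)$.

\emph{Step 3: removing the diagonal.} For such $g$ and large $N$, we have $R_N(g)=\tilde\mu_N(g)-g(0)$. Hence $\limsup R_N(g)\le\int g$. If $g(0)=0$, we also get $\liminf R_N(g)\ge\int g$. The functional $R_N$ is positive, and $g$ has even nonnegative minorants in $C_c(\R)$ that vanish at $0$ and have integral arbitrarily close to $\int g$. So $R_N(g)\to\int g$ without the assumption $g(0)=0$.

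Finally, $R_N$ vanishes on odd functions. The theorem follows by linearity.
\end{proof}

\subsection{Proof of Corollary \ref{cor:windows}}

\begin{proof}[Proof of Corollary \ref{cor:windows}]
By Fubini's theorem, almost every $\alpha\in\cD$ has $(\alpha,\beta')\in\cG_V$ for almost every $\beta'$. For such $\alpha$, the closed set
\begin{equation*}
\Omega_N=\Big\{\beta'\in\T:\ \Big|R_N(g;\alpha,\beta')-\int g\Big|\ge\eta\Big\}
\end{equation*}
has measure tending to zero. By \eqref{eq:cov}, $R_N^b(g;\alpha,\beta)=R_N(g;\alpha,\beta+2\alpha b)$. For every $\beta$, the sequence $\beta+2\alpha b$ is equidistributed. The upper density of its visits to $\Omega_N$ is therefore at most the measure of $\Omega_N$.
\end{proof}

\appendix

\section{Auxiliary estimates}\label{app}

\subsection{Proof of Lemma \ref{lem:local}}\label{app:local}

\begin{proof}
By the Schur test, $V_I^\ep$ is holomorphic and uniformly bounded for $|\ep|<2\rho$. This proves (1).

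The power series of the exponential gives
\begin{equation*}
e^{-isV_I^\ep}(n,m)=e^{\ep(n-m)}e^{-isV_I}(n,m).
\end{equation*}
Taking $\ep=\pm\rho$, we get $|e^{-isV_I}(n,m)|\le Ae^{-\rho|n-m|}$ for $0\le s\le1$. The vector $Ve^{-isV_I}\delta_n$ obeys the same bound. By Duhamel's formula,
\begin{equation*}
\|(C_I-C)\delta_n\|\le\int_0^1\|(1-P_I)Ve^{-isV_I}\delta_n\|\,ds\le Ae^{-\rho d_I(n)}.
\end{equation*}
This proves (2).

For (3), let $V_\circ^\ep$ be obtained from $V^\ep$ by deleting the entries that connect $I$ with its complement. The trace norm of $V^\ep-V_\circ^\ep$ is at most the sum of the moduli of these entries, hence at most $4\sum_m|m||\hat V(m)|e^{\rho|m|}$. By Duhamel's formula, $T_\circ=e^{-iV_\circ^\ep}D$ differs from $T$ by at most $A$ in trace norm. The restriction of $T_\circ$ to its reducing subspace $\ell^2(I)$ is $T_I$. Now replace the $k$ factors one at a time. All factors have norm at most $A$, and they are unitary when $\ep=0$.
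\end{proof}

\subsection{Proof of Lemma \ref{lem:weyl}}\label{app:weyl}

\begin{proof}
Let $z_n=e(k\alpha n^2+bn)$ for $n\in I$ and $z_n=0$ otherwise. For $1\le h<\ell$, summing a geometric series gives
\begin{equation*}
\Big|\sum_nz_{n+h}\bar z_n\Big|\le\frac1{2\|2kh\alpha\|_\T}\le Ak^2h^2.
\end{equation*}
Van der Corput's inequality \cite[Chapter 1]{KN74} states that, for $1\le H\le\ell$,
\begin{equation*}
\Big|\sum_nz_n\Big|^2\le\frac{2\ell^2}H+\frac{4\ell}H\sum_{h=1}^{H-1}\Big|\sum_nz_{n+h}\bar z_n\Big|.
\end{equation*}
With $H=\lfloor\ell^{1/4}\rfloor$, the right side is at most $A(\ell^{7/4}+k^2\ell^{3/2})\le A\ell^{7/4}$.
\end{proof}

\end{document}
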